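\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newenvironment{proof}{\noindent{\bf Proof: }}{\hfill$\Box$\medskip}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Top}{\operatorname{top}}
\newcommand{\up}{\operatorname{up}}
\newcommand{\poly}{\operatorname{poly}}

\title{Minimum-Norm Paths\\ and Shortest Paths with Many Budgets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of joining two vertices of a graph by a path whose
vector of arc lengths is smallest in a given symmetric norm. The best
ratio known to be achievable in polynomial time has been $O(\log\log n)$,
and the existence of a constant-factor algorithm has been open. We give a
deterministic polynomial-time approximation scheme. The exponent of its
running time is $O(\eps^{-1/2}\log(1/\eps))$, which is optimal up to the
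logarithm under the Exponential Time Hypothesis. The main step is an
algorithm for shortest paths with $K$ budgets that exceeds each budget by
a factor of at most $1+\eps$ and takes time $(1/\eps)^{O(K)}$ times a
fixed polynomial. Both algorithms extend from paths to additive dynamic
programs.
\end{abstract}

\section{Introduction}

The quality of a route is usually measured by the sum of its arc lengths
or by its longest arc. Many objectives lie in between: the $\ell_p$ norm
of the lengths, the sum of the $k$ largest lengths, a sum with
coefficients that decrease with rank, or the maximum of several such
quantities. All of them are {\em symmetric norms}, that is, norms that
are invariant under permutations and sign changes of the coordinates.

In precise terms, the {\em minimum-norm path problem} is the following.
We are given a digraph $G=(V,A)$ with $n$ vertices, lengths
$\ell(a)\ge 0$, two distinct vertices $s,t$, and an oracle that evaluates
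a symmetric norm $f$ on $\mathbb{R}^n$. For a path $P$, let
$x(P)\in\mathbb{R}^n$ list the lengths of its arcs in non-increasing
order, padded with zeros. We seek an $s$-$t$ path that minimizes
$f(x(P))$.

The difficulty is that a general norm watches about $\log n$ scales at
once. A good path may be allowed one very long arc, two arcs of a second
size, four of a third, and so on. This leads to the {\em budgeted path
problem}, in which every arc consumes $K$ resources and a path has to
respect a budget for each of them. The latter problem is well understood
for constant $K$, but here we need $K=\Theta(\log n)$.

\subsection*{Related Work}

Approximation algorithms for arbitrary symmetric norms were introduced by
Chakrabarty and Swamy~\cite{CS}, who obtained constant factors for load
balancing and clustering. Ibrahimpur and Swamy~\cite{IS} improved the
factor for load balancing to $2+\eps$. Like the work of Byrka, Sornat, and
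Spoerhase~\cite{BSS} on ordered $k$-median, these papers guess the sorted
cost vector of an optimum at logarithmically many positions.

Minimum-norm paths can be found exactly for special norms, such as the
sum of the $k$ largest entries~\cite{PA}. The general case was taken up by
Chen, Li, Rabani, and Zhang~\cite{CLRZ}, whose paper is the closest to
ours. They reduce norm minimization, up to a constant factor, to a
problem with logarithmically many budgets, and they show that the natural
linear program for paths has a large integrality gap. They obtain the
ratio $O(\log\log n)$ in polynomial time, and a constant ratio in time
$n^{O(\log\log n)}$. Their work leaves open whether a constant ratio is
possible in polynomial time, and we know of no later improvement.

Approximation schemes for paths with a constant number of budgets go back
to Hansen~\cite{Han} and Warburton~\cite{War}; see also Papadimitriou and
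Yannakakis~\cite{PY}. They take time $(n/\eps)^{O(K)}$. If costs are
rounded only at the levels of a divide-and-conquer scheme, the base of
this power becomes polylogarithmic in $n$. For $K=\Theta(\log n)$, this
is still $n^{\Theta(\log\log n)}$. When $K$ is unrestricted, Kasperski and
Zieli\'nski~\cite{KZ} show that minimizing the largest of the $K$ costs
within a factor $\log^{1-\eps}K$ is quasi-NP-hard, and Li, Xu, and
Zhang~\cite{LXZ} achieve the ratio $O(\log n\log K)$ in quasi-polynomial
time.

Our approach has a parallel in a different area. To select points with maximum
total rectilinear distance, Fekete and Meijer~\cite{FM} divide an unknown
optimum into a constant number of equal shares and enumerate the cells
that hold them. In each cell they take the points that are extreme in one
suitable direction, and they bound what this linear choice neglects. We
treat the pieces of an optimal path similarly, with cells in the space
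of cost vectors. In our setting no fixed direction will do, so the
direction for a piece depends on the errors made on earlier pieces. The
quadratic potential that governs this choice is the one in Blackwell's
approachability theorem~\cite{Bla}, and the device of freezing coordinates
that come close to failure is familiar from Beck's work on the local
lemma~\cite{Beck}. What is new is that these tools together reduce a
problem with $K$ budgets to problems with $K/2$ budgets.

\subsection*{Main Results}

All of our algorithms are deterministic. We prove the following.

\begin{itemize}
\item
If some path meets $K$ given budgets, then a path that meets them up to a
factor $1+\eps$ can be found in time $(1/\eps)^{O(K)}$ times a fixed
polynomial. One further linear objective can be handled without any loss
(Theorem~\ref{th:budgets}).

\item
The minimum-norm path problem has a polynomial-time approximation scheme,
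with running time $(n/\eps)^{O(\eps^{-1/2}\log(1/\eps))}$ times a fixed
polynomial (Theorem~\ref{th:ptas}).

\item
There is no fully polynomial scheme unless P=NP, and the exponent cannot
be $o(\eps^{-1/2})$ unless the Exponential Time Hypothesis fails
(Theorem~\ref{th:lower}).

\item
Both algorithms carry over to every problem that is solved by an additive
dynamic program of polynomial size (Theorem~\ref{th:dp}).
\end{itemize}

\section{Preliminaries}

All input numbers are non-negative rationals. We write $\poly$ for a
polynomial in the input length whose degree depends neither on $K$ nor on
$\eps$. We assume that $1/\eps$ is an integer and $\eps\le 1/2$.
Inequalities between vectors are read coordinatewise, $\one$ is the
all-ones vector, and $z^+=\max(z,0)$. An undirected edge is treated as
two opposite arcs.

An {\em instance with $K$ budgets} assigns to every arc $a$ a {\em cost}
$c(a)\in\mathbb{Q}_{\ge0}^K$ and a {\em price}
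$p(a)\in\mathbb{Q}_{\ge0}$. Both add up along walks. Deleting the cycles
of a walk leaves a path with the same ends and increases neither
quantity. Budgets are scaled to $1$, and a path $P$ is {\em feasible} if
$c(P)\le\one$.

It is essential that we treat all pairs of ends together. An
{\em $\eps$-table} holds at most one $u$-$v$ path for every ordered pair
$(u,v)$ of vertices, subject to two conditions:
\begin{itemize}
\item[(T1)] Every entry $Q$ satisfies $c(Q)\le(1+\eps)\one$.
\item[(T2)] If $P$ is a feasible $u$-$v$ path, then $(u,v)$ has an entry
$Q$, and $p(Q)\le p(P)$.
\end{itemize}

For $x\in\mathbb{R}^n_{\ge0}$, let $\Top_k(x)$ be the sum of the $k$
largest entries, and let $h_\theta(x)=\sum_i(x_i-\theta)^+$. Since
$x_i\le\theta+(x_i-\theta)^+$, we have
\begin{equation}\label{eq:top}
\Top_k(x)\le k\theta+h_\theta(x)\qquad\text{for all }\theta\ge0.
\end{equation}
This bound is a standard tool for ordered objectives~\cite{OT}. We also
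use Fan's dominance theorem~\cite{Fan}: if $x,y\in\mathbb{R}^n_{\ge0}$ and
$\Top_k(y)\le\alpha\Top_k(x)$ for $k=1,\dots,n$, then
$f(y)\le\alpha f(x)$ for every symmetric norm $f$.

\section{A Fixed Number of Budgets}

We begin with the classical rounding algorithm. We state it for
concatenations of arbitrary given paths, as this form is needed later.

\begin{lemma}\label{le:concat}
Let $\mathcal F$ be a family of paths, and let $1/\eta$ be a positive
integer. In time polynomial in the input length, $|\mathcal F|$, and
$(2/\eta+1)^K$, we can compute a table that satisfies (T1) and has the
following property. If $Q_1,\dots,Q_h\in\mathcal F$ concatenate to a
$u$-$v$ walk and
\[
\sum_{i=1}^h c(Q_i)+h\eta\one\le(1+\eps)\one,
\]
then $(u,v)$ has an entry of price at most $\sum_i p(Q_i)$.
\end{lemma}

\begin{proof}
Let $\hat c(Q)$ arise from $c(Q)$ by rounding each coordinate up to a
multiple of $\eta$. Form a digraph on the pairs $(v,z)$ with $v\in V$ and
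$z\in(\eta\mathbb Z\cap[0,1+\eps])^K$. A $v$-$v'$ path $Q\in\mathcal F$
gives an arc of weight $p(Q)$ from $(v,z)$ to $(v',z+\hat c(Q))$ whenever
both nodes exist. For each pair $(u,v)$, find a path of least weight from
$(u,0)$ to a node with first component $v$, if there is one. Expand it to
a walk in $G$, delete cycles, and enter the result in the table.

As $c\le\hat c$, condition (T1) holds. As $\hat c\le c+\eta\one$, the
sequence $Q_1,\dots,Q_h$ is one of the paths over which we have minimized.
\end{proof}

\begin{theorem}[see \cite{Han,War}]\label{th:fixed}
For constant $K$, an $\eps$-table can be computed in time polynomial in
the input length and $1/\eps$.
\end{theorem}

\begin{proof}
Use Lemma~\ref{le:concat} with the single arcs as $\mathcal F$ and
$\eta=\eps/n$. A path has fewer than $n$ arcs.
\end{proof}

\section{A Variable Number of Budgets}\label{sec:variable}

Now let $K$ be part of the input. By Theorem~\ref{th:fixed} we may assume
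$K\ge16$.

The plan is as follows. We cut a feasible path into a number of pieces
that depends only on $\eps$. With so few pieces, Lemma~\ref{le:concat} can
use a grid that is independent of $n$ and $K$. It remains to find good
substitutes for the pieces. A substitute does not have to imitate its
piece in all $K$ coordinates. We control a small set of coordinates
individually, the others only in groups of four, and in addition one
linear direction. This makes at most $K/2$ budgets, so substitutes can be
computed recursively. A single substitute may be far more expensive than
its piece in some coordinates, but the directions can be chosen so that
these errors do not pile up.

Set
\[
\delta=\frac{\eps}{8},\qquad
\beta=\frac{\delta^2}{1280},\qquad
m=\frac{32}{\beta},\qquad
\eta=\frac{\delta}{8m}.
\]
The numbers $1/\delta$, $\delta/\beta$, $m$, and $1/\eta$ are integers of
size $(1/\eps)^{O(1)}$. Fix a partition of $\{1,\dots,K\}$ into
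$\lceil K/4\rceil$ {\em groups} of at most four coordinates.

A {\em guess} is a triple $(b,T,g)$ that consists of
\begin{itemize}
\item a vector $b\in\{\eta,2\eta,\dots,1\}^K$, the upper corner of a cell;
\item a set $T\subseteq\{1,\dots,K\}$ with $|T|\le K/8$;
\item a direction $g\in\{0,\beta,2\beta,\dots,\delta\}^K$ that vanishes
on $T$.
\end{itemize}
The {\em forms} of the guess are the following linear functions of
$y\in\mathbb R^K$, where those that vanish identically are left out:
\[
y_j\quad(j\in T),\qquad\quad
\sum_{j\in B\setminus T}y_j\quad(B\text{ a group}),\qquad\quad
\langle g,y\rangle .
\]
Every form $\varphi$ has non-negative coefficients, and $\varphi(b)>0$. A
vector $y\ge0$ {\em fits} the guess if $\varphi(y)\le(1+\delta)\varphi(b)$
for all of its forms. The {\em derived instance} of the guess has the same
graph and the same prices as the given one. It has one budget for each
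form $\varphi$, in which arc $a$ costs $\varphi(c(a))/\varphi(b)$.

The algorithm has two steps.
\begin{enumerate}
\item For every guess, recursively compute a $\delta$-table of the derived
instance. Let $\mathcal F$ consist of all entries of these tables and all
single arcs.
\item Return the table that Lemma~\ref{le:concat} produces from
$\mathcal F$ and $\eta$, using the costs $c$.
\end{enumerate}

We analyze it in four lemmas. The first one shows that the recursion makes
progress.

\begin{lemma}\label{le:count}
There are $(1/\eps)^{O(K)}$ guesses, and every derived instance has at
most $K/2$ budgets.
\end{lemma}

\begin{proof}
There are at most $(1/\eta)^K\,2^K\,(\delta/\beta+1)^K$ guesses. The
number of forms is at most $K/8+\lceil K/4\rceil+1\le 3K/8+2$, which is at
most $K/2$ because $K\ge16$.
\end{proof}

Call a path $Q$ {\em light} if $\|c(Q)\|_1\le K/m$.

\begin{lemma}\label{le:split}
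Every feasible path is a concatenation of at most $2m$ pieces, each of
which is a single arc or a light path.
\end{lemma}

\begin{proof}
As long as the remaining path is not light, remove its longest light
initial segment, which may be empty, and the arc that follows. Each round
removes more than $K/m$ from a total of $\|c(P)\|_1\le K$. Hence there are
fewer than $m$ rounds.
\end{proof}

The next lemma is the heart of the argument. It concerns only vectors and
makes no reference to the graph.

\begin{lemma}\label{le:steer}
Let $b^1,\dots,b^r\in\{\eta,2\eta,\dots,1\}^K$ satisfy
\[
\|b^i\|_1\le\frac{2K}{m}\quad\text{for all }i,
\qquad\qquad
\sum_{i=1}^r\|b^i\|_1\le2K .
\]
For each $i$, let $Y_i$ be a set of non-negative vectors such that every
guess $(b^i,T,g)$ is fitted by some member of $Y_i$. Then there are
vectors $y^i\in Y_i$ with
\[
\sum_{i=1}^r y^i\le(1+\delta)\sum_{i=1}^r b^i+2\delta\one .
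\]
\end{lemma}

\begin{proof}
We choose $y^1,y^2,\dots$ in turn. Along with them we define vectors
$z^0=0,z^1,z^2,\dots$ such that
\begin{align}
&\sum_{e\le i}\bigl(y^e-(1+\delta)b^e\bigr)\le z^i,\label{eq:i1}\\
&0\le z^i\le2\delta\one,\label{eq:i2}\\
&\|z^i\|_2^2\le40\beta\sum_{e\le i}\|b^e\|_1.\label{eq:i3}
\end{align}
For $i=r$, the first two statements give the lemma. All three hold for
$i=0$. Assume them for $i-1$, and write $z=z^{i-1}$ and $b=b^i$. Put
\[
T=\{\,j: b_j>\beta\,\}\cup\{\,j: z_j\ge\delta\,\}.
\]
The first set has at most $2K/(m\beta)=K/16$ elements. By (\ref{eq:i3}),
the second has at most $80\beta K/\delta^2=K/16$ elements. Thus
$|T|\le K/8$. For $j\notin T$, let $g_j$ be $z_j$ rounded down to a
multiple of $\beta$, and for $j\in T$ let $g_j=0$. Then $(b,T,g)$ is a
guess. Choose $y=y^i\in Y_i$ to fit it, and define
\[
\Delta_j=
\begin{cases}
y_j-(1+\delta)b_j&\text{if }j\notin T,\\
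0&\text{if }j\in T,
\end{cases}
\qquad\qquad z^i=(z+\Delta)^+ .
\]

For $j\in T$, the form $y_j$ gives $y_j-(1+\delta)b_j\le0$. So
$y-(1+\delta)b\le\Delta$, and (\ref{eq:i1}) follows.

For $j\notin T$, the form of the group of $j$ involves at most four
coordinates, and $b$ is at most $\beta$ in each of them. Hence
$0\le y_j\le4(1+\delta)\beta\le8\beta$. Since also
$0\le(1+\delta)b_j\le2\beta$, we get
\[
\|\Delta\|_\infty\le8\beta\le\delta .
\]
Only coordinates with $z_j<\delta$ can change, which proves (\ref{eq:i2}).

Adding up the inequalities of all groups gives
$\sum_{j\notin T}y_j\le(1+\delta)\|b\|_1$, and therefore
\[
\|\Delta\|_1\le2(1+\delta)\|b\|_1\le4\|b\|_1 .
\]
The last form gives $\langle g,\Delta\rangle\le0$. Since
$|z_j-g_j|\le\beta$ wherever $\Delta_j\ne0$, it follows that
$\langle z,\Delta\rangle\le\beta\|\Delta\|_1$. Consequently,
\begin{align*}
\|z^i\|_2^2\le\|z+\Delta\|_2^2
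&\le\|z\|_2^2+2\langle z,\Delta\rangle
      +\|\Delta\|_\infty\|\Delta\|_1\\
&\le\|z\|_2^2+10\beta\|\Delta\|_1
 \le\|z\|_2^2+40\beta\|b\|_1 ,
\end{align*}
which is (\ref{eq:i3}).
\end{proof}

Note that the adaptive choice of $T$ and $g$ takes place only in the
analysis. The algorithm has already solved the derived instance of every
guess, for every pair of ends.

\begin{lemma}\label{le:correct}
If the recursive calls return $\delta$-tables, then the algorithm returns
an $\eps$-table.
\end{lemma}

\begin{proof}
Lemma~\ref{le:concat} guarantees (T1). For (T2), let $P$ be a feasible
$u$-$v$ path, and split it as in Lemma~\ref{le:split}. We only use that
the number $h$ of pieces is at most $8m$, so that $h\eta\le\delta$. Let
$x^0$ be the total cost of the single arcs, and let $P_1,\dots,P_r$ be the
other pieces, with costs $x^1,\dots,x^r$. Round each coordinate of $x^i$
up to a positive multiple of $\eta$, and call the result $b^i$. Then
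$x^i\le b^i\le x^i+\eta\one$ and $b^i\le\one$. Moreover,
\[
\|b^i\|_1\le\frac Km+K\eta\le\frac{2K}m,
\qquad
\sum_{i=1}^r\|b^i\|_1\le K+r\eta K\le2K .
\]

Let $Y_i$ be the set of costs of those paths in $\mathcal F$ that have the
same ends as $P_i$ and price at most $p(P_i)$. Consider a guess
$(b^i,T,g)$. Each of its forms satisfies $\varphi(x^i)\le\varphi(b^i)$, so
$P_i$ is feasible in the derived instance. By (T2), the $\delta$-table of
that instance has an entry with the ends of $P_i$ and price at most
$p(P_i)$. By (T1), the cost of this entry fits the guess. Thus
Lemma~\ref{le:steer} applies.

Replace each $P_i$ by a path whose cost is the vector $y^i$ supplied by
that lemma, chosen as in the definition of $Y_i$. We obtain a $u$-$v$ walk
that consists of $h$ members of $\mathcal F$ and has price at most $p(P)$.
Its cost satisfies
\begin{align*}
x^0+\sum_{i=1}^r y^i+h\eta\one
&\le(1+\delta)\Bigl(x^0+\sum_{i=1}^r x^i+\delta\one\Bigr)+3\delta\one\\
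&\le\bigl((1+\delta)^2+3\delta\bigr)\one\le(1+\eps)\one .
\end{align*}
Now Lemma~\ref{le:concat} yields (T2).
\end{proof}

It remains to add up the work over all levels of the recursion.

\begin{theorem}\label{th:budgets}
For any instance with $K$ budgets, an $\eps$-table can be computed in time
$(1/\eps)^{O(K)}\poly$.
\end{theorem}

\begin{proof}
Correctness follows by induction from Lemma~\ref{le:correct}, with
Theorem~\ref{th:fixed} for fewer than $16$ budgets. By
Lemma~\ref{le:count}, a call at depth $i$ has at most $K/2^i$ budgets. Its
accuracy is $\eps_i=\eps/8^i$. The depth is at most $\log_2K$, so
$1/\eps_i\le K^3/\eps$. For an absolute constant $C$, the logarithm of the
number of calls at any one depth is at most
\[
C\sum_{i\ge0}\frac{K}{2^i}\Bigl(\log_2\frac1\eps+3i\Bigr)
=O\Bigl(K\log\frac1\eps\Bigr).
\]
Apart from its own recursive calls, a call at depth $i$ with at least $16$
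budgets takes time $(1/\eps_i)^{O(K/2^i)}\poly$, which is
$(1/\eps)^{O(K)}\poly$. A call with fewer budgets takes time
$(K/\eps)^{O(1)}\poly$.

Finally, the coefficients of the forms and the values $\varphi(b)$ have
$O(\log(K/\eps))$ bits. If all costs are written over a common
denominator, each level of the recursion therefore adds only
$O(K\log(K/\eps))$ bits to them.
\end{proof}

\section{Paths of Minimum Norm}

To pass from norms to budgets, we divide the sorted length vector of an
optimal path into strips of consecutive ranks. We guess one threshold per
strip and neglect the variation inside the strips, in the manner
of~\cite{FM}. Our strips are narrow both in rank and in length. The
neglected amount is the product of the two widths, so relative width about
$\sqrt\eps$ is enough.

Let $\sigma=1/\lceil\sqrt{8/\eps}\,\rceil$, so that $\sigma\le1/4$ and
$8\sigma^2\le\eps$. Let $\Gamma$ consist of the numbers
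$(\sigma^2/n)(1+\sigma^2)^i$ for $i=0,1,2,\dots$, up to the first one that
is at least $n$. For $0\le\xi\le n$, let $\up(\xi)$ be the least element
of $\Gamma$ that is at least $\xi$. Then
\begin{equation}\label{eq:up}
\xi\le\up(\xi)\le(1+\sigma^2)\xi+\sigma^2/n .
\end{equation}
Put $K=1+\lceil\log_{1+\sigma}(2n^2/\sigma^2)\rceil$. We have
$K=\Theta(\sigma^{-1}\log(n/\sigma))$ and $|\Gamma|=O(K/\sigma)$. A
{\em profile} is a pair of sequences $\theta_1\ge\dots\ge\theta_K$ and
$B_1\le\dots\le B_K$ of elements of $\Gamma$.

\begin{lemma}\label{le:profile}
Let $1=x_1\ge x_2\ge\dots\ge x_n\ge0$. There is a profile with the
following two properties.
\begin{itemize}
\item[(a)] $h_{\theta_j}(x)\le B_j$ for all $j$.
\item[(b)] If $y\in\mathbb R^n_{\ge0}$ and
$h_{\theta_j}(y)\le(1+\sigma^2)B_j$ for all $j$, then
$\Top_k(y)\le(1+\eps)\Top_k(x)$ for all $k$.
\end{itemize}
\end{lemma}

\begin{proof}
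Let $w_k=\up(x_k)$. Divide the ranks $1,\dots,n$ into strips from left to
right. The strip that begins at rank $a$ contains all $k\ge a$ with
\[
k\le(1+\sigma)a\qquad\text{and}\qquad w_a\le(1+\sigma)w_k .
\]
From the beginning of one strip to the beginning of the next, the quotient
$a/w_a$ grows by a factor of more than $1+\sigma$. It always lies between
$1/2$ and $n^2/\sigma^2$, so there are at most $K$ strips. If the $j$th
strip begins at $a$, set $\theta_j=w_a$ and $B_j=\up(h_{\theta_j}(x))$.
Repeat the last pair if there are fewer than $K$ strips. This is a
profile, and (a) holds.

For (b), let $k$ lie in the $j$th strip, which begins at $a$, and write
$\theta=\theta_j$. Then
\[
k\theta+h_\theta(w)-\Top_k(w)=\sum_{i=a}^k(w_a-w_i)
\le(k-a)(w_a-w_k)\le\sigma^2kw_k\le\sigma^2\Top_k(w).
\]
By (\ref{eq:top}), (\ref{eq:up}), and $x\le w$, we obtain
\begin{align*}
\Top_k(y)\le k\theta+(1+\sigma^2)B_j
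&\le(1+\sigma^2)^2\bigl(k\theta+h_\theta(w)\bigr)+2\sigma^2\\
&\le(1+\sigma^2)^3\Top_k(w)+2\sigma^2 .
\end{align*}
Since $\Top_k(x)\ge1$, inequality (\ref{eq:up}) also gives
$\Top_k(w)\le(1+2\sigma^2)\Top_k(x)$. For $\sigma\le1/4$ we have
$(1+\sigma^2)^3(1+2\sigma^2)\le e^{5\sigma^2}\le1+6\sigma^2$. Altogether,
$\Top_k(y)\le(1+8\sigma^2)\Top_k(x)$.
\end{proof}

\begin{theorem}\label{th:ptas}
In time $(n/\eps)^{O(\eps^{-1/2}\log(1/\eps))}\poly$ we can compute a list
of $s$-$t$ paths such that, for every symmetric norm $f$, some path $Q$ in
the list satisfies
\[
f(x(Q))\le(1+\eps)\min_P f(x(P)),
\]
where $P$ ranges over all $s$-$t$ paths. In particular, the minimum-norm
path problem has a polynomial-time approximation scheme.
\end{theorem}

\begin{proof}
Put an ordinary shortest path on the list; this covers the case that the
minimum is $0$. Then try every positive arc length $\Lambda$ and every
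profile. Give arc $a$ the price $0$ and the costs
\[
c_j(a)=\frac{(\ell(a)/\Lambda-\theta_j)^+}{B_j},\qquad j=1,\dots,K .
\]
Compute a $\sigma^2$-table by Theorem~\ref{th:budgets}, and add its entry
for $(s,t)$ to the list if there is one.

Let $P$ be an $s$-$t$ path whose longest arc has length $\Lambda>0$, and
consider the profile that Lemma~\ref{le:profile} assigns to
$x(P)/\Lambda$. By (a), the path $P$ is feasible, so there is an entry
$Q$. By (T1) and (b), we have $\Top_k(x(Q))\le(1+\eps)\Top_k(x(P))$ for
all $k$. Fan's theorem gives $f(x(Q))\le(1+\eps)f(x(P))$.

The number of profiles is at most
\[
\binom{|\Gamma|+K}{K}^2\le\bigl(e(1+|\Gamma|/K)\bigr)^{2K}
=(1/\sigma)^{O(K)},
\]
and each table takes time $(1/\sigma)^{O(K)}\poly$. This is the stated
bound. To solve the problem for a given $f$, evaluate $f$ on every path in
the list.
\end{proof}

The square root in the exponent cannot be avoided. We use the Exponential
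Time Hypothesis (ETH) in the following form, which is equivalent to the
usual one by the sparsification lemma~\cite{IPZ}: there is a $\gamma>0$
such that 3-SAT with $M$ clauses cannot be decided in time
$O(2^{\gamma M})$.

\begin{theorem}\label{th:lower}
Unless P=NP, the minimum-norm path problem has no fully polynomial
approximation scheme. Under ETH, it has no approximation scheme with
running time $F(\eps)\,L^{o(1/\sqrt\eps)}$, where $L$ is the input length
and $F$ is any function. Both statements hold for norms that are given
explicitly as a maximum of multiples of the functions $\Top_k$.
\end{theorem}

\begin{proof}
Take a formula with $M$ clauses of three literals each, and an integer
$q\ge1$. Put $H=\lceil M/q\rceil$, and label the clauses by distinct pairs
$(i,j)$ with $0\le i<H$ and $1\le j\le q$. For the clause $C$ with label
$(i,j)$, let
\[
d_C=2^{H-i},\qquad\mu_C=4^i,\qquad\lambda_C=(3q+3j)\,d_C .
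\]
The intervals $[\lambda_C-d_C,\lambda_C+d_C]$ are pairwise disjoint, and
those with smaller $i$ lie further to the right.

The graph is a chain with one link per variable. A link consists of two
parallel routes, one for each truth value, so $s$-$t$ paths correspond to
assignments. An occurrence of the variable in a clause $C$ contributes
$2\mu_C$ arcs to each route. On the route that makes the literal true, all
of them have length $\lambda_C$. On the other route, half of them have
length $\lambda_C+d_C$ and half have length $\lambda_C-d_C$.

Every $s$-$t$ path thus has $6\mu_C$ arcs that belong to $C$, of total
length $6\mu_C\lambda_C$. Let $n_C$ and $S_C$ be the number and the total
length of its arcs that belong to clauses $C'$ with
$\lambda_{C'}>\lambda_C$. Neither number depends on the path. Put
$k_C=n_C+3\mu_C$. If $P$ makes exactly $\nu$ literals of $C$ false, then
\[
\Top_{k_C}(x(P))=S_C+3\mu_C\lambda_C+\nu\mu_Cd_C .
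\]
Let $D_C$ be this value for $\nu=2$, and define the symmetric norm
$f(x)=\max_C\Top_{k_C}(|x|)/D_C$. If $C$ has label $(i,j)$, then
\[
D_C\le S_C+6\mu_C\lambda_C\le36q^2\sum_{i'\le i}2^{H+i'}
\le72q^2\mu_Cd_C .
\]
So the optimum is at most $1$ if the formula is satisfiable, and at least
$1+1/(72q^2)$ if it is not. An approximation with $\eps=1/(100q^2)$
decides which case holds.

The input length is $(Mq)^{O(1)}2^{O(M/q)}$. The choice $q=M$ proves the
first statement. For the second, let $q$ be a large constant. The assumed
scheme decides the formula in time $M^{O(1)}2^{\gamma_qM}$, where
$\gamma_q\to0$ as $q\to\infty$. This contradicts ETH.
\end{proof}

\section{Implications}

Theorem~\ref{th:budgets} applies directly to the {\em min-max} path
problem, in which the arc lengths are given in $K$ scenarios and
$\|c(P)\|_\infty$ is to be minimized. If $W$ is the minimum of
$\|c(P)\|_1$, the optimum lies between $W/K$ and $W$. Trying the budgets
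$(1+\eps)^iW/K$ gives the ratio $(1+\eps)^2$ in time
$(1/\eps)^{O(K)}\poly$. Hence this problem has a polynomial-time
approximation scheme for $K=O(\log n)$.

The linear dependence of the exponent on $K$ is necessary under ETH. Take
a chain of variables as above, with one budget per clause, and charge
$1/2$ to a clause for each of its literals that is made false. The optimum
is at most $1$ for satisfiable formulas and $3/2$ for the others, so no
ratio below $3/2$ is possible in time $2^{o(K)}\poly$.

Our arguments use little about paths beyond the fact that they can be cut
into a few exchangeable pieces. An {\em additive dynamic program} is given
by a set of states and a set of rules. A rule has one state as its head
and at most two states as its tails. It carries a cost vector and a price,
or a length if a norm is to be minimized. A {\em derivation} of a state
$X$ is a rooted tree of rules whose root has head $X$, and in which every
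tail of a rule is the head of a corresponding child. If we omit the
subtree below one tail $Y$, we get a {\em fragment} of type $(X,Y)$, and
we call that tail its {\em hole}. A derivation of $X$ counts as a fragment
of type $(X,\bot)$. Costs and prices are summed over the nodes, and the
length vector lists the lengths of the nodes. We assume that no fragment
has more than $N$ nodes, where $N$ is given in unary.

\begin{theorem}\label{th:dp}
Theorems~\ref{th:budgets} and~\ref{th:ptas} hold for the derivations of an
additive dynamic program, with $N$ in place of $n$.
\end{theorem}

\begin{proof}
Tables now have one entry per type, and single rules take the place of
single arcs. We have to supply counterparts of Lemmas~\ref{le:concat}
and~\ref{le:split}.

A fragment that is assembled from $h$ pieces has a top piece with at most
two open tails. Each of these tails is either the hole or is continued by
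a fragment assembled from fewer pieces. By induction on $h$, we can
therefore compute a fragment of least price for every type, every $h\le N$,
and every sum of rounded costs in $(\eta\mathbb Z\cap[0,1+\eps])^K$. This
replaces Lemma~\ref{le:concat}. With single rules and $\eta=\eps/N$, it
also replaces Theorem~\ref{th:fixed}.

To split a feasible fragment, give every node the $\ell_1$ norm of its
cost as a weight, and visit the nodes from the leaves upwards. Mark a node
if its weight, together with that of the descendants it reaches through
unmarked nodes only, exceeds $K/m$. Fewer than $m$ nodes get marked, and
every component of unmarked nodes is light. Next mark the node that
carries the hole, if there is one, and then the lowest common ancestors of
all pairs of marked nodes. There are now fewer than $2m$ marked nodes, and
hence fewer than $4m$ unmarked components. No component has two marked
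nodes hanging from it, as it would contain their lowest common ancestor.
So each component is a light fragment. The marked nodes and the components
together form fewer than $6m$ pieces.

The proof of Lemma~\ref{le:correct} allows for $8m$ pieces, and exchanging
a piece for a fragment of the same type preserves the type of the whole.
The remaining proofs are unchanged; for Theorem~\ref{th:ptas}, the list
starts with a derivation of least total length.
\end{proof}

For example, Theorem~\ref{th:dp} gives approximation schemes, under every
symmetric norm, for triangulating a simple polygon with weighted diagonals
and for $s$-$t$ cuts and perfect matchings in graphs of bounded treewidth.
In each case the usual dynamic program accounts for every chosen diagonal
or edge exactly once.

\section{Conclusions}

We have shown that minimum-norm paths can be approximated arbitrarily well
in polynomial time, where the best earlier ratio was $O(\log\log n)$.
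Under ETH, the exponent of the running time is determined up to a factor
of $O(\log(1/\eps))$. The reason behind the result is that a short piece of
a solution only has to be controlled in half as many coordinates as the
whole, provided that one of them is a well-chosen direction. We have made
no attempt to keep the constants small, and the algorithm is not practical
as stated.

Chen et al.~\cite{CLRZ} also consider minimum-norm perfect matchings and
$s$-$t$ cuts in general graphs. Our method does not settle these cases,
because we do not know how to divide such solutions into independent
pieces with small interfaces. It would be interesting to know whether they
admit a constant factor.

\begin{thebibliography}{99}

\bibitem{Beck}
J.~Beck.
An algorithmic approach to the Lov\'asz local lemma~I.
{\em Random Structures and Algorithms}, 2:343--365, 1991.

\bibitem{Bla}
D.~Blackwell.
An analog of the minimax theorem for vector payoffs.
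{\em Pacific Journal of Mathematics}, 6:1--8, 1956.

\bibitem{BSS}
J.~Byrka, K.~Sornat, and J.~Spoerhase.
Constant-factor approximation for ordered $k$-median.
In {\em Proc.\ STOC}, 2018.

\bibitem{CS}
D.~Chakrabarty and C.~Swamy.
Approximation algorithms for minimum norm and ordered optimization
problems.
In {\em Proc.\ STOC}, 2019.

\bibitem{CLRZ}
K.~Chen, J.~Li, Y.~Rabani, and Y.~Zhang.
New results on a general class of minimum norm optimization problems.
In {\em Proc.\ ICALP}, 2025.

\bibitem{Fan}
K.~Fan.
Maximum properties and inequalities for the eigenvalues of completely
continuous operators.
{\em Proc.\ National Academy of Sciences USA}, 37:760--766, 1951.

\bibitem{FM}
S.~P. Fekete and H.~Meijer.
Maximum dispersion and geometric maximum weight cliques.
{\em Algorithmica}, 38:501--511, 2004. arXiv:cs/0310037.

\bibitem{Han}
P.~Hansen.
Bicriterion path problems.
In {\em Multiple Criteria Decision Making Theory and Application},
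pages 109--127. Springer, 1980.

\bibitem{IS}
S.~Ibrahimpur and C.~Swamy.
Minimum-norm load balancing is (almost) as easy as minimizing makespan.
In {\em Proc.\ ICALP}, 2021.

\bibitem{IPZ}
R.~Impagliazzo, R.~Paturi, and F.~Zane.
Which problems have strongly exponential complexity?
{\em Journal of Computer and System Sciences}, 63:512--530, 2001.

\bibitem{KZ}
A.~Kasperski and P.~Zieli\'nski.
On the approximability of minmax (regret) network optimization problems.
{\em Information Processing Letters}, 109:262--266, 2009.

\bibitem{LXZ}
S.~Li, C.~Xu, and R.~Zhang.
Polylogarithmic approximations for robust $s$-$t$ path.
In {\em Proc.\ ICALP}, 2024.

\bibitem{OT}
W.~Ogryczak and A.~Tamir.
Minimizing the sum of the $k$ largest functions in linear time.
{\em Information Processing Letters}, 85:117--122, 2003.

\bibitem{PY}
C.~H. Papadimitriou and M.~Yannakakis.
On the approximability of trade-offs and optimal access of web sources.
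In {\em Proc.\ FOCS}, 2000.

\bibitem{PA}
A.~P. Punnen and Y.~P. Aneja.
On $k$-sum optimization.
{\em Operations Research Letters}, 18:233--236, 1996.

\bibitem{War}
A.~Warburton.
Approximation of Pareto optima in multiple-objective, shortest-path
problems.
{\em Operations Research}, 35:70--79, 1987.

\end{thebibliography}

\end{document}
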